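# $L^p$-estimates for the 2D wave equation in an arbitrary magnetic field of finite variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar operator $H=(i\nabla+A)^2+V$, where the magnetic field is an arbitrary finite measure and $V\ge0$ is integrable. We prove that, for $1<p<\infty$, the operators $H$ and $-\Delta$ have exactly the same $L^p$ spectral multipliers, with constants depending only on $p$ and the total mass of the fields. In particular, the wave equation satisfies the endpoint Miyachi–Peral estimate and the sharp local smoothing estimate. The main ingredients are a Bessel equation for the resolvent kernel and an approximate intertwining operator built from angular Hilbert transforms.

**Key Words:** $L^p$-estimates; Scaling-critical magnetic field; Wave operators; Spectral multipliers; Wave equation.

## 1. Introduction

This paper concerns the $L^p$-theory of the wave equation
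$$\partial_{tt}u+Hu=0,\qquad H=(i\nabla+A)^2+V,\qquad (t,x)\in\mathbb R\times\mathbb R^2. \tag{1.1}$$
Our only assumption is that
$$B:=\operatorname{curl}A\ \text{ is a finite signed measure},\qquad 0\le V\in L^1,\qquad |B|(\mathbb R^2)+\|V\|_1\le M. \tag{1.2}$$
Here $A\in L^{4/3}_{\rm loc}$ is real. The operator $H$ is defined by the form $\|(i\nabla+A)u\|_2^2+\int V|u|^2$ on all $u\in L^2\cap L^4$ for which it is finite. Condition (1.2) is invariant under scaling. The Aharonov–Bohm Hamiltonian, with its Friedrichs extension, is the case $B=2\pi\alpha\delta_0$, $V=0$. The class also contains all integrable fields, infinitely many solenoids with summable fluxes, and fields carried by curves or fractals.

For $-\Delta$ on $\mathbb R^2$, Miyachi [Mi] and Peral [P] showed that the wave group loses exactly $|1/p-1/2|$ derivatives in $L^p$. Guth, Wang and Zhang [GWZ] proved the sharp local smoothing estimate, and Carleson and Sjölin [CS] settled the Bochner–Riesz problem. For rapidly decaying electric potentials with a regular zero energy, such results can be transferred by Yajima's $L^p$ bounds for wave operators [Ya]. See [BS] for structure formulas in three dimensions.

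Magnetic fields are harder, since nonzero flux makes $A$ long range. For one solenoid, Fanelli, Zhang and Zheng [FZZ] computed the wave kernel, and Miao, Yan and Zhang [MYZ] treated Bochner–Riesz means. Wang, Zhang, Zhang and Zheng [WZZZ] proved the fixed-time estimate with a loss larger than $|1/p-1/2|$, and asked which functions of the operator are bounded on $L^p$. For potentials homogeneous about one point, this question is answered by the intertwining operators of [FSWZZ] and by the wave operator bounds of D'Ancona, Gao and Zhang [DGZ]. All these works separate variables. Without homogeneity, there are weighted decay estimates for regular fields [Ko] and Strichartz estimates for finitely many solenoids [YZ].

We answer the question for the whole class (1.2).

**Theorem 1.1.** *Assume (1.2) and let $1<p_1\le p_2<\infty$. For every bounded Borel function $F$,*
$$\|F(\sqrt{-\Delta})\|_{p_1\to p_2}\le\|F(\sqrt H)\|_{p_1\to p_2}\le C(M,p_1,p_2)\,\|F(\sqrt{-\Delta})\|_{p_1\to p_2}.$$

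**Remark 1.1.** No smallness, regularity, decay rate or spectral condition is assumed. The total variation cannot be replaced by $\|B\|_r$ with $r\neq1$. By scaling, such a bound would hold for all fields, and in the limit for the constant field. The Landau levels then contradict the case $p_1<p_2=2$.

For equation (1.1) we obtain the following.

**Theorem 1.2.** *Assume (1.2). The following bounds hold with constants depending only on $M$ and the exponents.*

1. *If $1<p<\infty$ and $s=|\frac1p-\frac12|$, then $\|(1+H)^{-s/2}e^{it\sqrt H}\|_{p\to p}\le C(1+|t|)^s$.*
2. *If $1\le p\le\infty$, then $\|\sin(t\sqrt H)/\sqrt H\|_{p\to p}\le C|t|$.*
3. *If $2\le p<\infty$ and $s>\max\{0,\frac12-\frac2p\}$, then $\|(1+H)^{-s/2}e^{it\sqrt H}f\|_{L^p([1,2]\times\mathbb R^2)}\le C\|f\|_p$.*
4. *If $1<p<\infty$ and $\delta>\max\{0,|\frac2p-1|-\frac12\}$, then $\sup_{\lambda>0}\|(1-H/\lambda^2)_+^\delta\|_{p\to p}\le C$.*

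Parts 1 and 2 extend both wave estimates of [WZZZ] to every field in (1.2), and part 1 includes the endpoint.

Call $H$ *regular* if $B,V\in C_c^\infty$, $A$ is smooth, and $A=\alpha\nabla\theta$ for large $|x|$, where $\theta$ is the polar angle. The last condition is only a choice of gauge. The core of the paper is a uniform bound for such operators.

**Theorem 1.3.** *Let $H$ be regular and satisfy (1.2). The unitary wave operator $W=\operatorname*{s-lim}_{t\to-\infty}e^{itH}e^{it\Delta}$ satisfies*
$$\|W\|_{p\to p}+\|W^*\|_{p\to p}\le C(M,p),\qquad 1<p<\infty.$$

**Remark 1.2.** The wave operators of one solenoid are unbounded on $L^1$ and $L^\infty$ [DGZ]. Our constants are not explicit in $M$, because Lemma 3.3 uses compactness.

We now outline the proof. The free resolvent kernel solves Bessel's equation in the spectral parameter. The magnetic kernel solves the same equation with a source that is quadratic in the kernel and controlled by the total variation. This shows that the wave kernel concentrates near the light cone.

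Next, a wave passing a point flux at $z$ acquires opposite phases on the two sides of $z$. To first order, this is the Hilbert transform on circles centred at $z$. An ordered exponential of these transforms is bounded on $L^p$, and it intertwines $H$ and $-\Delta$ up to a superposition of point sources. The kernel estimates control these sources.

Several ideas are borrowed. The approximate intertwiner plays the role of an Isozaki–Kitada modifier [IK], and Proposition 4.2 is an $L^p$ analogue of Kato smoothness [Ka]. Logarithmic potentials were used for measure-valued fields in [EV]. The Appendix follows the Carleman strategy of [IJ, KT], and the lower bound in Theorem 1.1 is a transplantation argument as in [KST].

Section 2 contains the basic tools. Sections 3 and 4 estimate the resolvent and wave kernels. Theorem 1.3 is proved in Section 5, and Theorems 1.1 and 1.2 in Section 6. The Appendix proves a uniqueness theorem used in Section 3.

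## 2. Preliminaries

### 2.1. Notation

The operator $H$ is regular until Section 6. Constants may depend on $M$, on exponents and on cutoffs, but not otherwise on $H$. We put $\Pi=-i\nabla-A$ and $X^\perp=(-X_2,X_1)$, and we call $\mu=|B|+V\,dx$ the *mass*.

For $j\in\mathbb Z^2$, let $Q_j$ be the unit square centred at $j$, with indicator $1_j$. Let $\|u\|_{\ell^p}$ be the $\ell^p$ norm of the sequence $\|1_ju\|_2$. Fix a smooth partition of unity $\chi_j=\chi_0(\cdot-j)\geq0$ supported in the discs $D(j,1)$.

For $\gamma=\operatorname{Re}\kappa>0$ we write
$$R=R(\kappa)=(H+\kappa^2)^{-1},\qquad \dot R=\partial_\kappa R,\qquad S=R(10),\qquad \zeta=100-\kappa^2 .$$
For $k\ge1$,
$$R=\sum_{n=1}^{2k}\zeta^{n-1}S^n+\zeta^{2k}S^kRS^k. \tag{2.1}$$
Given points $x,y,z$, set
$$d=|x-y|,\quad \ell_1=|x-z|,\quad \ell_2=|z-y|,\quad \ell=\min(\ell_1,\ell_2),\quad L=\ell_1+\ell_2,\quad q=L-d.$$
The free resolvent kernel is $G=K_0(\kappa d)/2\pi$. For $|\kappa|d\ge1$ we have $|G|\approx(|\kappa|d)^{-1/2}e^{-\gamma d}$. Expanding the square shows that
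$$|s_2(z-x)+s_1(z-y)|^2\le s_1s_2\big((s_1+s_2)^2-d^2\big)\qquad\text{if } s_1\ge\ell_1,\ s_2\ge\ell_2. \tag{2.2}$$

We use three standard facts.

* **(F1)** The diamagnetic and Kato inequalities hold: $|e^{-tH}(x,y)|\le e^{t\Delta}(x,y)$, $|\nabla|u||\le|\Pi u|$ and $-\Delta|u|\le|Hu|$. Hence local sup bounds and Caccioppoli's inequality hold uniformly in $H$.
* **(F2)** We have $R=\kappa^{-1}\int_0^\infty e^{-\kappa t}\cos(t\sqrt H)\,dt$, and waves propagate at speed at most one.
* **(F3)** For $\psi\in C_c^\infty(0,\infty)$ and $1<p<\infty$, we have $\|(\psi(2^{-j}\sqrt H)g)_j\|_{L^p(\ell^2)}\lesssim\|g\|_p$. This follows from (F1) and [Ou, Theorem 7.23].

### 2.2. Smoothing the field

Let $\eta\ge0$ be a radial mollifier supported in $D(0,r_0)$, with $r_0\ge1$. Put $\mathsf k=\frac1{2\pi}(\log|x|-\eta*\log|x|)$. Then $\mathsf k\le0$, $\mathsf k$ is supported in $D(0,r_0)$, and $\Delta\mathsf k=\delta_0-\eta$.

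Let $H_*=\Pi_*^2$ be regular, with $\|B_*\|_\infty\lesssim1$. Suppose that $H$ has the potentials $A=A_*+\nabla^\perp\mathsf k*b$ and $V$, where $b\in C_c^\infty$ and $\|b\|_1+\|V\|_1\le M$. Put
$$K=S-S_*,\qquad m_j=\int e^{-|z-j|}(|b|+V)\,dz,\qquad\text{so that}\quad \sum_jm_j\lesssim M.$$
Unless stated otherwise, we take $b=B$ and $B_*=\eta*B$.

**Lemma 2.1.** *Let $f$ be supported in $Q_k$ with $\|f\|_2\le1$. Put $u=Sf$ and $v=S_*f$. With all norms taken on $Q_j$,*
$$\|u-v\|_2+\|\Pi u-\Pi_*v\|_{6/5}+\|\Pi u-\Pi_*v\|_2^2\le C(M,r_0)\,m_je^{-5|j-k|}.$$
*In particular, $\|1_jK1_k\|\lesssim m_je^{-5|j-k|}$.*

*Proof.* Put $\tilde A=A-A_*$, $\phi_\pm=\mathsf k*b_\pm\le0$ and $\rho=e^{\phi_++\phi_-}$. Let $\mu_i$ be the integral of $|b|+V$ over $D(i,r_0+3)$. On $Q_i$,
$$\|\nabla\phi_\pm\|_{3/2}+\|1-\rho\|_6+\|e^{\phi_\pm}\nabla\phi_\pm\|_2^2\lesssim\mu_i .$$
The first two bounds follow from Young's inequality. For the third, test $\Delta(e^{2\phi_\pm}-1)\ge4e^{2\phi_\pm}|\nabla\phi_\pm|^2-2\eta*b_\pm$ against a cutoff.

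Consider more generally $v=S_*(f+\Pi_*\cdot\Phi)$, with $f,\Phi$ supported in $Q_k$ and $\|f\|_2+\|\Phi\|_6\le1$. Agmon's estimate and elliptic regularity in a local gauge give $\|v\|_\infty+\|\Pi_*v\|_6\lesssim e^{-9|i-k|}$ on $Q_i$. A direct computation gives
$$\Pi(\rho v)=\Pi_*v+E,\qquad (H+100)(\rho v)=f+\Pi\cdot\Phi+r,\qquad r=\Pi\cdot E+V\rho v+e,$$
where
$$E=(\rho-1)\Pi_*v-(i\nabla\rho+\tilde A\rho)v,\qquad e=\tilde A\cdot(\Phi-\Pi_*v)+100(\rho-1)v.$$
On $Q_i$ we therefore have
$$\|E\|_{6/5}+\|e\|_{6/5}\lesssim\mu_ie^{-9|i-k|},\qquad \|E\|_2+\|V^{1/2}\rho v\|_2\lesssim\mu_i^{1/2}e^{-9|i-k|}.$$

The form domain of $H$ embeds in $L^6$ by (F1). Hence Agmon's estimate bounds the form norm of $Sr$ on $Q_j$ by $\sum_i\mu_i^{1/2}e^{-9|j-i|-9|i-k|}$. When $\Phi=0$ we have $u=\rho v-Sr$, which proves the bound for the third norm.

For the other two norms, take data $f',\Phi'$ on $Q_j$, with corresponding $v',r'$. Then
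$$\langle Sr,f'+\Pi\cdot\Phi'\rangle=\langle r,\rho v'\rangle-\langle r,Sr'\rangle .$$
The first term is $O(\sum_i\mu_ie^{-9|j-i|-9|i-k|})$. The second is $O(\sum_{i,i'}(\mu_i\mu_{i'})^{1/2}e^{-9(|j-i'|+|i'-i|+|i-k|)})$. Both are $O(m_je^{-5|j-k|})$, and duality finishes the proof. ∎

### 2.3. The force and Bessel's equation

For a real vector field $X=X(z)$, define the force $\mathcal F_X$ by
$$\langle\mathcal F_Xu,v\rangle=\int BX^\perp\cdot(\Pi u\,\bar v+u\,\overline{\Pi v})-\operatorname{div}(VX)\,u\bar v .$$
Put $P_X=\frac12(X\cdot\Pi+\Pi\cdot X)$. The relation $[\Pi_1,\Pi_2]=iB$ gives the virial identity
$$i[H,P_X]=\sum_{k,l}\Pi_k(\partial_kX_l+\partial_lX_k)\Pi_l-\tfrac12\Delta\operatorname{div}X+V\operatorname{div}X+\mathcal F_X. \tag{2.3}$$

**Lemma 2.2.** *Let $r_0=1$ and $N_i(u)=\sup_{D(i,3)}(|u|+|Hu|)$. For affine $X$,*
$$|\langle\mathcal F_{\chi_iX}u,v\rangle|\lesssim m_i\,(|X(i)|+|\nabla X|)\,N_i(u)N_i(v).$$

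*Proof.* Normalize the three factors to be one. Let $\chi\in C_c^\infty(D(i,2))$ equal one near $\operatorname{supp}\chi_i$. Put $u_*=S_*(H+100)(\chi u)$, and define $v_*$ in the same way.

By Caccioppoli's inequality, $\|(H+100)(\chi u)\|_2\lesssim1$. So Lemma 2.1 applies to $u-u_*$, and $\|\Pi_*u_*\|_6\lesssim1$. Also $H_*u_*=Hu+100(u-u_*)$ on $\operatorname{supp}\chi_i$.

Apply (2.3), with the field $\chi_iX$, to $(u,v)$ for $H$ and to $(u_*,v_*)$ for $H_*$. Write each commutator in the form $i\langle Pu,Hv\rangle-i\langle Hu,Pv\rangle$, and subtract. By Lemma 2.1, all terms other than the two forces cancel up to $O(m_i)$. The force for $H_*$ is $O(m_i)$, because $|B_*|\lesssim m_i$ on $D(i,1)$. ∎

**Lemma 2.3.** *The resolvent kernel satisfies*
$$\kappa\big(\partial_\kappa^2+\kappa^{-1}\partial_\kappa-d^2\big)R(x,y)=-\big(R\,\mathcal F_{z-x}\,\dot R+\dot R\,\mathcal F_{z-y}\,R\big)(x,y). \tag{2.4}$$

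*Proof.* All operators below preserve the Schwartz class. By (2.3), $i[H,\Pi_j]=\mathcal F_{e_j}$ and $i[H,P_z]=2H+\mathcal F_z$. Hence
$$[x_j,R]=-2iR\Pi_jR=-2i\Pi_jR^2+2R\mathcal F_{e_j}R^2=-2iR^2\Pi_j-2R^2\mathcal F_{e_j}R .$$
Use the last two expressions in $x_j[x_j,R]$ and $[x_j,R]x_j$ respectively. This gives
$$\sum_j[x_j,[x_j,R]]=4R^2-2i[P_z,R^2]+2\sum_j\big(x_jR\mathcal F_{e_j}R^2+R^2\mathcal F_{e_j}Rx_j\big).$$
Moreover,
$$-2i[P_z,R^2]=-8HR^3-2R\mathcal F_zR^2-2R^2\mathcal F_zR.$$
Finally, $4R^2-8HR^3=\ddot R+\dot R/\kappa$ and $\dot R=-2\kappa R^2$. ∎

## 3. The kernel of the resolvent

**Proposition 3.1.** *For all $\operatorname{Re}\kappa>0$ and $x\ne y$, we have $|R(\kappa;x,y)|\le C(M)\,|G|$.*

### 3.1. Weak fields

**Lemma 3.2.** *There is $\epsilon(M)>0$ with the following property. If $V=0$ and $\|B\|_\infty\le\epsilon(M)$, then for $|\kappa|\ge1$,*
$$|R|\lesssim|G|,\qquad|\dot R+dR|\lesssim(\gamma|\kappa|)^{-1/2}|G| .$$

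*Proof.* The quantity
$$\epsilon_1=\sup_x\int|B(z)|\big(|z-x|^{-1/2}+|z-x|^{-3/2}\big)dz$$
tends to zero with $\|B\|_\infty$ when $M$ is fixed.

**Step 1: the bootstrap.** Fix $|\kappa_0|\ge1$ and $0<\delta\le\frac12\operatorname{Re}\kappa_0$. Let $\kappa$ range over the ray $\kappa_0+[0,\infty)$. Put $a=R/G$, and consider only pairs with $|\kappa|d\ge1$. Define:

* $\mathcal N=1+\sup e^{-\delta d}|a|$;
* $N(x,y)$, the supremum of $e^{-\delta d}|a|$ over the ray and over pairs in $D(x,1)\times D(y,1)$;
* $n(\kappa)$, the supremum of $e^{-\delta d}|\dot a|$ over all pairs and over $\kappa+[0,\infty)$.

By (F2) and local sup bounds, $|a|\le C_\kappa d^{1/2}$, locally uniformly in $\kappa$. By (F1), $|R|\le K_0(d\sqrt{\operatorname{Re}\kappa^2})/2\pi$ when $\operatorname{Re}\kappa^2>0$. Thus, far out along the ray and near it, $e^{-\delta d}|a|\le C_*$ with $C_*$ absolute. For fixed $x,y$ we also have $\limsup|a|\le1$ along the ray.

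By Cauchy's estimate, $n$ is finite and $\mathcal N$ varies continuously as $\kappa_0$ moves along the ray. It therefore suffices to find $A_0=A_0(M)\ge C_*+1$ such that $\mathcal N\le A_0+2$ implies $\mathcal N\le A_0+1$.

**Step 2: bounds for one factor.** Put $E(s)=(|\kappa|s)^{-1/2}e^{-(\gamma-\delta)s}$ and $R^\flat=\dot R+\ell_2R$. The number $\ell_2$ is frozen when we differentiate in $z$. At $(z,y)$,
$$\begin{aligned}|R|+(|\kappa|+\ell_2^{-1})^{-1}|\Pi_zR|&\lesssim\mathcal N\,E(\ell_2),\\ |R^\flat|+(|\kappa|+\ell_2^{-1})^{-1}|\Pi_zR^\flat|&\lesssim(n+\mathcal N/|\kappa|)\,E(\ell_2).\end{aligned}\tag{3.1}$$

For $|\kappa|\ell_2\ge1$, the undifferentiated bounds follow from the definitions. In $D(y,1/|\kappa|)$, use Kato's inequality and the maximum principle for $-\Delta-|\kappa|^2$. They give $|R|\lesssim\mathcal N\log(2/|\kappa|\ell_2)$ and $|\dot R|\lesssim n+\mathcal N/|\kappa|$.

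The gradient bounds are interior estimates on the disc of radius $\frac12\min(\ell_2,|\kappa|^{-1})$, in a local gauge. If $\ell_2\ge3$, we may replace $\mathcal N$ by $N(z,y)$ in the first line. The same bounds hold for the factor at $(x,z)$.

**Step 3: integration of Bessel's equation.** The left side of (2.4) equals $G^{-1}\partial_\kappa(\kappa G^2\dot a)$. On the right side, substitute $\dot R=R^\flat-\ell_iR$. The terms without $R^\flat$ carry the vector $\ell_2(z-x)+\ell_1(z-y)$, to which (2.2) applies.

Let $\mathcal P(z)=N(x,z)N(z,y)$ if $\ell\ge3$, and $\mathcal P(z)=\mathcal N^2$ otherwise. By (3.1), the right side of (2.4) is at most
$$C\int|B|(1+\ell^{-1})e^{-(\gamma-\delta)L}\Big\{\sqrt{qL}\,\mathcal P+\sqrt{L/\ell}\;\mathcal N(n+\mathcal N/|\kappa|)\Big\}dz .$$
Multiply by $G$ and integrate along the ray from infinity. The integration gains a factor $1/L$, so
$$e^{-\delta d}|\dot a|\lesssim|\kappa|^{-1/2}\int|B|(1+\ell^{-1})e^{-\gamma q/2}\Big\{\sqrt q\,\mathcal P+\ell^{-1/2}\mathcal N(n+\mathcal N/|\kappa|)\Big\}dz. \tag{3.2}$$
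The constant here is absolute. If $\epsilon_1\mathcal N$ is small, we can absorb $n$ and obtain
$$n\lesssim(1+M)\,\mathcal N^2(\gamma|\kappa|)^{-1/2}. \tag{3.3}$$

**Step 4: ordering.** Integrate (3.2) along the ray once more, using (3.3) and
$$\int_0^\infty|\kappa+t|^{-1/2}\sqrt q\,e^{-tq/2}dt\lesssim\min(1,q^{-1/2}).$$
Fix a large integer $n_0$. Let $\Gamma(x,y)$ be the set of $z$ with $\ell\ge5$ for which both $z-y$ and $x-z$ make an angle at most $1/n_0$ with $x-y$. Off this set, $\min(1,q^{-1/2})\lesssim n_0\ell^{-1/2}$.

Thus, if $\epsilon_1$ is small in terms of $n_0,M,A_0$,
$$N(x,y)\le2+C_0\int_{\Gamma(x,y)}|B(z)|\,N(x,z)N(z,y)\,dz, \tag{3.4}$$
where $C_0$ is absolute.

Iterate (3.4) to depth $n_0$. The terms are indexed by binary trees, and at most $4^k$ trees have $k$ internal vertices. Every segment that occurs makes an angle at most $1$ with $x-y$. The $k$ integration points are therefore strictly ordered in that direction, and their integral is at most $M^k/k!$. A tree that reaches depth $n_0$ has $k\ge n_0$. Hence
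$$N(x,y)\le2e^{8C_0M}+(A_0+2)\sum_{k\ge n_0}\frac{(4C_0M(A_0+2))^k}{k!}.$$

Take $A_0=C_*+1+2e^{8C_0M}$. Choose $n_0$ so that the last term is at most one, and then choose $\epsilon(M)$. This closes the bootstrap. Letting $\delta\to0$, the lemma follows from (3.3) and Step 2. ∎

For the rest of this section, fix $r_0=r_0(M)$ so large that Lemma 3.2 applies to $H_*$. Put $Z=(\zeta^{-1}-S)^{-1}=\zeta+\zeta^2R$, and define $Z_*$ in the same way. For $|\kappa|=1$,
$$\|1_jZ_*1_k\|\lesssim\langle j-k\rangle^{-1/2}e^{-\gamma|j-k|}. \tag{3.5}$$

### 3.2. A uniform local bound

**Lemma 3.3.** *If $|\kappa|=1$, then $\|1_jR(\kappa)1_k\|\le C(M)$.*

*Proof.* Suppose not. After translations, there are $H_n$, $\kappa_n$ and smooth $f_n$, each supported in one square, such that $u_n=R_n(\kappa_n)f_n$ satisfies
$$\|u_n\|_{\ell^\infty}=\|1_0u_n\|_2=1,\qquad\|f_n\|_2\to0.$$
Necessarily $\gamma_n\to0$. By (F1) and Caccioppoli's inequality, we may assume that $|u_n|\to U\ne0$ in $L^2_{\rm loc}$. By Proposition A.1, it suffices to prove
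$$\int_{|x|\le T}U^2=o(T). \tag{3.6}$$

We drop the index $n$ from the operators. Then $u_n=Z_*g_n$, where $g_n=Ku_n+\zeta^{-1}Sf_n$ and $\|g_n\|_{\ell^1}\lesssim1$. Consider the quadratic form
$$\mathcal Q_\kappa(h)=|\operatorname{Im}\langle Z_*(\kappa)h,h\rangle|\approx\gamma\|Z_*(\kappa)h\|_2^2 .$$
Since $K$ is self-adjoint, $\mathcal Q_{\kappa_n}(g_n)\to0$.

Passing to a subsequence, assume that $\|1_kg_n\|_2\to b_k$ for each $k$. Put $h_n=\sum_{|k|\le\rho}1_kg_n$ and $\tau(\rho)=\sum_{|k|>\rho}b_k$. By (3.5),
$$\limsup_n\|1_jZ_*(g_n-h_n)\|_2\lesssim\sum_{|k|>\rho}b_k\langle j-k\rangle^{-1/2}. \tag{3.7}$$
Expanding $\mathcal Q_{\kappa_n}(g_n)$ and using (3.7) for the cross terms, we get $\limsup\mathcal Q_{\kappa_n}(h_n)\lesssim\tau(\rho)$.

By Lemma 3.2, $e^{\kappa d}R_*$ is $\frac12$-Hölder continuous along horizontal rays. Therefore
$$\frac1T\int_{|x|\le T}|Z_*(\kappa_n)h_n|^2\lesssim\mathcal Q_{\kappa_n+1/T}(h_n)+\frac{C_\rho}T\le\mathcal Q_{\kappa_n}(h_n)+\frac{C_\rho'}{\sqrt T}.$$
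Together with (3.7), this gives
$$\limsup_{T\to\infty}\frac1T\int_{|x|\le T}U^2\lesssim\tau(\rho)+\tau(\rho)^2.$$
Letting $\rho\to\infty$ proves (3.6). ∎

### 3.3. The proof of Proposition 3.1

By scaling, assume $|\kappa|=1$. Put
$$|||T|||=\sup_{j,k}\langle j-k\rangle^{1/2}e^{\gamma|j-k|}\|1_jT1_k\|.$$
By (2.1) with $k=1$ and (F1), it suffices to show that $|||Z|||\lesssim1$.

Call $i$ *light* if $\int\chi_i\,d\mu\le\epsilon'$, and *heavy* otherwise. Let $H^0$ be the operator obtained from $H_*$ by adding the parts $\chi_iB$ and $\chi_iV$ for the light $i$, as in Section 2.2. Its coefficients satisfy $m_j\lesssim\epsilon'$ and $\sum m_j\lesssim M$. By Lemma 2.1,
$$|||T_1KT_2|||\lesssim|||T_1|||\,|||T_2|||\,\sup_k\sum_jm_j\langle j-k\rangle^{-1/2}.$$
The last factor is small if $\epsilon'=\epsilon'(M)$ is small. The Neumann series and (3.5) then give $|||Z^0|||\lesssim1$.

Now add the heavy parts one at a time. There are at most $M/\epsilon'$ of them, and every intermediate operator has mass at most $M$. Two consecutive operators $H',H''$ differ only in $D(i,r_0+1)$. By (F2), $K'=S''-S'$ satisfies $\|1_jK'1_k\|\lesssim e^{-9|j-i|-9|k-i|}$. In the identity
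$$Z''=Z'+Z'K'Z'+Z'K'Z''K'Z',$$
bound the middle factor $Z''$ by Lemma 3.3. This shows that $|||Z'|||\lesssim1$ implies $|||Z''|||\lesssim1$. ∎

## 4. The kernel of the wave propagator

From now on $r_0=1$. For $\psi\in C_c^\infty(\mathbb R\setminus\{0\})$, define the frequency-localized retarded kernel
$$k_\psi(t;x,y)=\int e^{-it\lambda}\psi(\lambda)R(0-i\lambda;x,y)\,d\lambda .$$
Define also its normalized majorant
$$\mathcal K_\psi(t;x,y)=\langle t-d\rangle^{-10}+\big(\langle\,\cdot\,\rangle^{-20}*\langle t\rangle^{1/2}|k_\psi|\big)(t,x,y),$$
where the convolution is taken in all five variables.

### 4.1. Concentration near the light cone

**Proposition 4.1.** *We have $\mathcal K_\psi\lesssim\langle t-d\rangle^{-1/2}$, and $\mathcal K_\psi\lesssim\langle t-d\rangle^{-10}$ for $t\le d$. Moreover, for $\beta<\frac12$,*
$$\int\langle t-d\rangle^{\beta}\mathcal K_\psi\,dt\lesssim1,\qquad\int\langle t-d\rangle^{1/2}\mathcal K_\psi\,dy\lesssim\langle t\rangle. \tag{4.1}$$

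*Proof.* Let $r=(S^2RS^2)(x,y)$. By (2.1), $R-\zeta^4r$ is a polynomial in $\kappa$ whose coefficients are $O(K_0(9d))$. These local terms contribute $O(\langle|t|+d\rangle^{-10})$ to $\mathcal K_\psi$. We may therefore replace $R$ by $\zeta^4r$ in the definition of $k_\psi$.

Call $f$ a *test function at $y$* if $|f(y')|\lesssim e^{-5|y'-y|}$. Test (2.4) against $f=S^2(\cdot,y)$ and $g=S^2(\cdot,x)$, and expand the integration variables about $x$ and $y$. We obtain
$$(\partial_\kappa^2-d^2)r=-\kappa^{-1}\sum_i\big\langle(R\,\mathcal F_{\chi_i(z-x)}\dot R+\dot R\,\mathcal F_{\chi_i(z-y)}R)f,g\big\rangle+\text{remainder}. \tag{4.2}$$
The remainder consists of three kinds of terms:

* the term $-\dot r/\kappa$;
* terms $O(\langle d\rangle)\langle Rf',g'\rangle$, with other test functions $f',g'$;
* sums like the displayed one, with constant unit vector fields and other test functions.

Below, $\ell_1,\ell_2,L,q$ refer to the point $z=i$.

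**Step 1: one derivative.** Let $\kappa=\gamma-i\lambda$, with $\lambda$ near $\operatorname{supp}\psi$ and $\gamma_1\le\gamma\le t_0\le1$. Put $P=\sup e^{\gamma d}|\dot r+dr|$. This is finite by Cauchy's estimate.

By Proposition 3.1, (2.1) and $HR=1-\kappa^2R$, every test function at $y$ satisfies
$$N_i(Rf)\lesssim\langle\ell_2\rangle^{-1/2}e^{-\gamma\ell_2},\qquad N_i((\dot R+\ell_2R)f)\lesssim(1+P)e^{-\gamma\ell_2}.$$
The same bounds hold for the other factor. Lemma 2.2 and (2.2) then give
$$e^{\gamma d}|(\partial_\kappa^2-d^2)r|\lesssim\langle d\rangle^{1/2}+P+\sum_im_ie^{-\gamma q}\big(\sqrt{qL}+\langle L\rangle^{1/2}(1+P)\big).$$

Write $\partial_\kappa^2-d^2=(\partial_\kappa-d)(\partial_\kappa+d)$ and integrate from $\operatorname{Re}\kappa=t_0$, where Cauchy's estimate applies. The integration gains $\min(t_0,1/L)$ in the sum and $\min(t_0,1/d)$ in the other terms. Thus
$$e^{\gamma d}|\dot r+dr|\le C_{t_0}\langle d\rangle^{-1/2}+C(1+P)\min(t_0^{1/2},\langle d\rangle^{-1/2})+C\sum_im_ie^{-\gamma q}\sqrt{q/L}.$$
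For $t_0=t_0(M)$ small, this gives $P\lesssim1$ independently of $\gamma_1$. Substituting back,
$$|\partial_\kappa(e^{\kappa d}r)|\lesssim\langle\gamma d\rangle^{-1/2}. \tag{4.3}$$

**Step 2: first consequences.** Let $\Lambda\ge1$. Compare $e^{\kappa d}r$ on the imaginary axis with its values on the line $\gamma=t_0/\Lambda$. By (4.3) and Plancherel's theorem,
$$\|k_\psi\|_{L^2(|t-d|\ge\Lambda)}\lesssim\Lambda^{-1}\langle d/\Lambda\rangle^{-1/2}.$$
Also $e^{\kappa d}r$ is holomorphic and $O(\langle d\rangle^{-1/2})$. Using an almost analytic extension of $\psi$, we get
$$|k_\psi|\lesssim_N\langle d\rangle^{-1/2}\langle t-d\rangle^{-N}\qquad(t\le d+1). \tag{4.4}$$
These estimates prove the two pointwise bounds. They also give
$$\|\mathcal K_\psi\|_{L^2_t}\lesssim1,\qquad\int_{t\le d+\Lambda}\mathcal K_\psi\,dt\lesssim\log(2+\Lambda). \tag{4.5}$$

**Step 3: a quadratic inequality.** Let $\psi_1=1$ near $\operatorname{supp}\psi$ and write $\mathcal K=\mathcal K_{\psi_1}$. We claim that
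$$\langle t\rangle^{1/2}|k_\psi(t;x,y)|\lesssim\langle t-d\rangle^{-1/2}\Big(\mathcal K(t;x,y)+\sum_im_i\int\mathcal K(t-s;x,i)\,\mathcal K(s;i,y)\,ds\Big). \tag{4.6}$$
By (4.4), we may assume $t\ge d+1$. Multiply (4.2) by $\psi\zeta^4$, take the Fourier transform in $\lambda$, and let $\gamma\to0$. Products become convolutions in times $s_1+s_2=t$. All cutoffs that occur can be taken inside $\{\psi_1=1\}$.

The left side gives $(t^2-d^2)k_\psi$. The linear remainders, including derivatives of the cutoffs, are $O(t^{1/2}\mathcal K)$.

Put $\delta_k=(\ell_k-s_k)_+$. By (2.1) and (4.4), the $N_i$-norm of the factor at time $s_2$ is
$$O\big(\langle s_2\rangle^{-1/2}\langle\delta_2\rangle^{-2}\mathcal K(s_2;i,y)\big),$$
and similarly for the other factor.

The main bilinear term has the vector field $X=s_2(z-x)+s_1(z-y)$. All other bilinear terms have vector fields of size $O(t+\delta_1+\delta_2)$. Apply (2.2) to the times $s_k+\delta_k$. In every case,
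$$|X(i)|+|\nabla X|\lesssim\langle\delta_1\rangle^2\langle\delta_2\rangle^2\big(\langle s_1\rangle\langle s_2\rangle\,t(t-d)\big)^{1/2}.$$
Lemma 2.2 now gives (4.6).

**Step 4: proof of (4.1).** By (4.5) and (4.6), the integral of $\langle t\rangle^{1/2}|k_\psi|$ over $t-d\approx\Lambda$ is $O(\Lambda^{-1/2}\log^2(2+\Lambda))$. This proves the first bound.

For the second, put $I_\psi(t)=\sup\int\mathcal K_\psi\,dy$, where the supremum is over $x$ and over all regular $H$ of mass at most $M$. Fix $\psi_0$ nonvanishing on $\pm[1,2]$. The pointwise bounds show that
$$I_{\psi_0}(t)\le A_1\langle t_+\rangle+A_2\langle t_+\rangle^2 \tag{4.7}$$
for some finite $A_1,A_2\ge0$.

Every $\psi$ is a finite sum of dilates of $\psi_0$ multiplied by smooth functions, and our class of operators is dilation invariant. Thus (4.7) implies the same bound for $I_\psi$, with constants $C_\psi(A_1+1)$ and $C_\psi A_2$.

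Now estimate $k_{\psi_0}$ by the pointwise bound where $|t-d|\le\Lambda$, and by (4.6) elsewhere. Use the first bound of (4.1) for the factor $\mathcal K(t-s;x,i)$. For $\Lambda$ large and fixed, we recover (4.7) with $(A_1,A_2)$ replaced by $(C_\Lambda+A_1/2,\,A_2/2)$.

Iteration gives $I_\psi(t)\lesssim\langle t_+\rangle$. One more application of (4.6) gains the weight $\langle t-d\rangle^{1/2}$. ∎

Let $\psi\in C_c^\infty(0,\infty)$. By Stone's formula and (F1), there is a cutoff $\psi_1$ such that
$$|e^{-it\sqrt H}\psi(\sqrt H)(x,y)|\lesssim\langle t\rangle^{-1/2}\mathcal K_{\psi_1}(|t|;x,y). \tag{4.8}$$

### 4.2. A square function estimate

Fix $z\in\mathbb R^2$ and $\psi\in C_c^\infty(0,\infty)$. For a function $u(s,x)$, put
$$[u]_j(t,z)=\sup_{s,x}\langle2^j(s-t,x-z)\rangle^{-30}|u(s,x)|.$$
Define
$$\Gamma_jh(t)=(1+2^j|t|)^{-1/2}\,\big[e^{-is\sqrt H}\psi(2^{-j}\sqrt H)h\big]_j(t,z).$$

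**Proposition 4.2.** *For $1<p<\infty$, uniformly in $z$,*
$$\|(\Gamma_jh_j)_j\|_{L^p(|t|dt;\,\ell^2)}\lesssim\|(h_j)_j\|_{L^p(\mathbb R^2;\,\ell^2)}.$$

*Proof.* Let $\mathcal K^j$ be the majorant in (4.8) for the operator rescaled by $2^j$. Then
$$\Gamma_jh(t)\lesssim\frac{2^{2j}}{\langle2^jt\rangle}\int\mathcal K^j(2^j|t|;2^jz,2^jy)\,|h(y)|\,dy.$$
For dyadic $\Lambda\geq1$, let $T_j^\Lambda$ be the linear operator with this kernel, restricted to $\langle2^j(|t|-|y-z|)\rangle\approx\Lambda$. We use two bounds for the family $(T_j^\Lambda)_j$.

First, by (4.1) and Schur's test, it has norm $O(\Lambda^{-\beta})$ on $L^u(\ell^u)$ for $1\le u\le\infty$.

Second, let $\bar h(r)$ be the mean of $|h|$ on the circle $|y-z|=r$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator on $(\mathbb R_+,r\,dr)$. The pointwise bounds of Proposition 4.1 give
$$|T_j^\Lambda h(t)|\lesssim\Lambda^{1/2}\mathcal M\bar h(|t|).$$
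Here the stronger bound applies when $\langle2^jt\rangle\ll\Lambda$. By the Fefferman–Stein inequality [FS], the family has norm $O(\Lambda^{1/2})$ on $L^{u_1}(\ell^{u_2})$ for all $1<u_1,u_2<\infty$.

Take $(1/u_1,1/u_2)$ close to $(1,0)$ or $(0,1)$. We can then interpolate to $L^p(\ell^2)$ with a weight $\theta<\frac12$ on the second bound, since $|\frac1p-\frac12|<\frac12$. The resulting norm $\Lambda^{\theta/2-(1-\theta)\beta}$ is summable when $\beta$ is close to $\frac12$. ∎

## 5. The proof of Theorem 1.3

Write $|D|=\sqrt{-\Delta}$. Outside a disc, $H$ equals an Aharonov–Bohm Hamiltonian $H_\alpha$, whose wave operators exist and are unitary [Ru, DGZ]. The difference of the heat semigroups is trace class for the pair $(H,H_\alpha)$, and in each partial wave for the pair $(H_\alpha,-\Delta)$. The spectrum of $H$ is absolutely continuous by Proposition 3.1. The Kato–Birman theory and the invariance principle [RS] therefore show that $W$ is unitary and that
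$$W=\operatorname*{s-lim}_{t\to-\infty}e^{it\sqrt H}e^{-it|D|}.$$

### 5.1. The approximate intertwiner

Let $\mathcal H_z$ be the multiplier $\operatorname{sgn}n$ on the angular Fourier modes about $z$. It commutes with $\Delta$ and is bounded on $L^p(\mathbb R^2)$, by the theorem of M. Riesz on each circle.

Write $\xi=\lambda(\cos\theta,\sin\theta)$. Choose $\chi(\theta)$ supported in $|\theta|\le\pi/4$ and equal to one for $|\theta|\le\pi/5$. Put
$$\Theta_z=-\chi(D)\,\mathcal H_z\,\chi(D).$$
Let $\mathcal X$ be the space of $L^2$ functions with Fourier support in $\{\frac12\le\lambda\le2,\ |\theta|\le\pi/4\}$. It is invariant under $\Theta_z$. Choose a smooth $\beta(\xi_2)$ supported in $|\xi_2|\le\frac14$ and equal to one for $|\xi_2|\le\frac18$.

**Lemma 5.1.** *Let $h\in\mathcal X$, $n\in\{0,1\}$ and $m(\xi)=\xi_1^n\beta(\xi_2)$. On the line $x_1=z_1$, for every $N$,*
$$|m(D)\Theta_zh(x)-\operatorname{sgn}(x_2-z_2)\,m(D)h(x)|\lesssim_N\langle x-z\rangle^{-N}\int\langle v\rangle^{-N}|h(z+v)|\,dv.$$

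*Proof.* Take $z=0$. Choose $\beta_1$ equal to one on $\operatorname{supp}\beta$ and supported in $|\xi_2|\le\frac13$. The commutator $[\beta_1(D_2),\operatorname{sgn}x_2]$ has kernel $O(\langle x_2\rangle^{-N}\langle y_2\rangle^{-N})$. We may therefore apply $\beta_1(D_2)$ to the second term.

At fixed $\lambda$, the two terms then act on $\hat h$ by the principal value kernels
$$\frac{m(\xi)\chi(\theta')}{2\pi i}\cot\frac{\theta-\theta'}2\qquad\text{and}\qquad\frac{\beta_1(\xi_2)\,m(\xi')}{\pi i}\,\frac{\cos\theta}{\sin\theta-\sin\theta'},$$
where $\xi'=\lambda(\cos\theta',\sin\theta')$. Their singularities at $\theta=\theta'$ agree. So the difference is smooth, and it is supported where $\cos\theta\ge c>0$.

Integration by parts in $\theta$ gives rapid decay in $x_2$. Integration by parts in $\xi'$ then gives rapid decay in $v$. ∎

Write $A_*=\nabla\phi+(a,0)$, where
$$a(x)=-\frac12\int B_*(x_1,z_2)\operatorname{sgn}(x_2-z_2)\,dz_2.$$
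Normalize $\phi$ so that $\phi=\alpha\arg(-x)$ for $x_1$ large and negative. Define $U(\sigma)$ by
$$D_\sigma U(\sigma)=-\frac12\Big(\int B_*(\sigma,z_2)\,\Theta_{(\sigma,z_2)}\,dz_2\Big)U(\sigma),\qquad U(-\infty)=1 .$$
For $f\in\mathcal X$, put
$$Jf(x)=e^{i\phi(x)}\big(\beta(D_2)U(x_1)f\big)(x).$$

The operator $U(\sigma)$ commutes with $\Delta$. Its Dyson series is an integral of the words $\Theta_{\mathbf z}=\Theta_{z^n}\cdots\Theta_{z^1}$, with $z^1_1<\dots<z^n_1<\sigma$. This integral is dominated, independently of $\sigma$, by the measure
$$d\nu(\mathbf z)=\sum_{n\ge0}1_{z^1_1<\dots<z_1^n}\prod_{k=1}^n(\eta*|B|)(z^k)\,dz^k .$$

**Lemma 5.2.** *Let $f\in\mathcal X$ have Fourier support in $|\theta|\le\frac1{20}$. Let $g$ have $\sqrt H$-spectrum in $[\frac14,4]$. Put $f(t)=e^{-it|D|}f$ and $g(t)=e^{-it\sqrt H}g$. Then*
$$\begin{aligned}|\langle We^{i\alpha\theta(D)}f,g\rangle|\lesssim{}&\int\big\langle|\beta(D_2)\Theta_{\mathbf z}f|,|g|\big\rangle\,d\nu(\mathbf z)\\&+\iiint[\Theta_{\mathbf z}f(\cdot)]_0(t,z)\,[g(\cdot)]_0(t,z)\,dt\,d\mu(z)\,d\nu(\mathbf z).\end{aligned}$$

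*Proof.* Put $\Phi(\sigma,x)=\beta(D_2)U(\sigma)f(x)$ and $\rho_n(x)=((D_\sigma-a)D_1^n\Phi)(x_1,x)$. Applying $D_1-a$ twice to $\Phi(x_1,x)$ gives
$$(H_*J+J\Delta)f=\Pi_{*,1}(e^{i\phi}\rho_0)+e^{i\phi}\rho_1 .$$
The function $\rho_n(x)$ is the integral, against $-\frac12B_*(x_1,z_2)\,dz_2$, of the difference in Lemma 5.1 with $h=U(x_1)f$.

With $S_0=(100-\Delta)^{-1}$, put
$$E:=SJ-JS_0=KJ-S_*(H_*J+J\Delta)S_0 .$$
Let $[h](z)=\sup_x\langle x-z\rangle^{-30}|h(x)|$. Lemmas 2.1 and 5.1, together with the exponential decay of $\Pi_*S_*$, give
$$|\langle Ef,g\rangle|\lesssim\iint[\Theta_{\mathbf z}f](z)\,[g](z)\,d\mu(z)\,d\nu(\mathbf z). \tag{5.1}$$

The quotient of $\lambda'-\lambda$ by $(\lambda'^2+100)^{-1}-(\lambda^2+100)^{-1}$ is smooth for $\lambda,\lambda'>0$. Cut it off near $[\frac14,4]^2$ and take its Fourier transform. This gives a Schwartz function $c$ such that
$$\frac d{dt}\langle Jf(t),g(t)\rangle=\iint c(s,s')\,\langle Ef(t+s),g(t+s')\rangle\,ds\,ds' . \tag{5.2}$$

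As $t\to-\infty$, each free wave $\Theta_{\mathbf z}f(t)$ leaves every half-plane $\{x_1>-C\}$. Far to the left we have $U(x_1)=1$. Hence
$$Jf(t)=e^{i\alpha\arg(-x)}f(t)+o(1)=e^{i\alpha\theta(D)}f(t)+o(1)\quad\text{in }L^2.$$
So $\langle Jf(t),g(t)\rangle\to\langle We^{i\alpha\theta(D)}f,g\rangle$. Integrate (5.2) over $(-\infty,0]$ and use (5.1). ∎

### 5.2. Summation over the frequencies

By a finite angular partition, rotations and Mikhlin's theorem, it suffices to estimate $\langle We^{i\alpha\theta(D)}f,g\rangle$ when $\hat f$ is supported in $|\theta|\le\frac1{20}$.

Let $f=\sum f_j$ be a Littlewood–Paley decomposition. Put $g_j=\psi(2^{-j}\sqrt H)g$, where $\psi=1$ on $[\frac12,2]$ and $\operatorname{supp}\psi\subset[\frac14,4]$. The intertwining property of $W$ gives
$$\langle We^{i\alpha\theta(D)}f,g\rangle=\sum_j\langle We^{i\alpha\theta(D)}f_j,g_j\rangle .$$
We apply Lemma 5.2, rescaled, to each term. The measure $\mu$ is the same for every $j$, and the time integral becomes $2^{-j}\int[\,\cdot\,]_j[\,\cdot\,]_j\,dt$.

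The rescaled measure $\nu$ can be parametrized independently of $j$. Its $n$-th term is
$$\frac1{n!}\prod_{k=1}^nd|B|(z^k)\,\eta(v^k)\,dv^k .$$
The corresponding word $\Theta^j$ is the product of the operators $\Theta_{z^k+2^{-j}v^k}$, arranged by first coordinate. For almost every choice of $(z^k,v^k)$, we claim that
$$\|(\Theta^jf_j)_j\|_{L^p(\ell^2)}\le(1+n^2)\,C^n\,\|(f_j)_j\|_{L^p(\ell^2)}. \tag{5.3}$$

Indeed, each $\Theta_{z^k}$ is bounded on $L^p(\ell^2)$ by the Marcinkiewicz–Zygmund theorem. On functions of frequency $2^j$, translation by $2^{-j}v^k$ is dominated by the maximal function. This proves the bound $C^n$ for any fixed arrangement. As $j$ varies, each pair of points changes order at most once, so at most $1+n^2$ arrangements occur. This proves (5.3).

By Hölder's inequality, (5.3), [FS] and (F3), the first terms from Lemma 5.2 sum to at most
$$C\sum_n\frac{(1+n^2)(CM)^n}{n!}\,\|f\|_p\|g\|_{p'}. \tag{5.4}$$

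For the second terms, let $\Gamma_j^0$ be the operator of Proposition 4.2 for $-\Delta$. The functions $[\,\cdot\,]_j$ are essentially constant on time intervals of length $2^{-j}$. Therefore
$$\sum_j2^{-j}\int[\Theta^jf_j(\cdot)]_j\,[g_j(\cdot)]_j\,dt\lesssim\int\sum_j\Gamma^0_j(\Theta^jf_j)\,\Gamma_jg_j\,|t|\,dt,$$
where $\Gamma_j$ and $\Gamma_j^0$ are defined with a cutoff equal to one on $[\frac14,4]$. Apply Proposition 4.2 with the exponents $p$ and $p'$, and then (5.3) and (F3). Integrating in $d\mu(z)$ and over the words gives the bound (5.4) again.

Thus $\|W\|_{p\to p}\le C(M,p)$ for every $1<p<\infty$. The bound for $W^*$ follows by duality. ∎

## 6. The proofs of Theorems 1.1 and 1.2

**Lemma 6.1.** *If $H$ satisfies (1.2), then it is a strong resolvent limit of operators $H_n$ that are gauge equivalent to regular operators of mass at most $M$.*

*Proof.* After a gauge transformation, $A=\nabla^\perp(\phi_+-\phi_-)$, where
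$$\phi_\pm(x)=\frac1{2\pi}\int\log\frac{|x-z|}{\langle z\rangle}\,dB_\pm(z).$$
Truncate $B_\pm$ and $V$ to $|z|\le n$, and mollify radially at scale $1/n$. This defines $\phi_{\pm,n}$, $A_n$ and $V_n$. We check Mosco convergence of the forms, which implies strong resolvent convergence.

We have $A_n\to A$ in $L^{4/3}_{\rm loc}$ and $V_n\to V$ in $L^1$. Sequences of bounded energy are bounded in $L^4$, by the diamagnetic inequality. Lower semicontinuity follows.

Outside open sets of arbitrarily small capacity, the subharmonic functions $\phi_\pm$ are finite and continuous [La]. Truncation and capacitary cutoffs show that the following functions form a core: bounded $u$ supported in a compact set $E$ on which $\phi_\pm$ are finite and continuous.

By Dini's theorem, $\psi_n=\phi_{\pm,n}-\phi_\pm$ tends to zero uniformly on $E$. Test $\Delta\psi_n$ against a cutoff times the truncation of $\psi_n$ at height $\sup_E|\psi_n|$. This gives
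$$\int_E|\nabla\psi_n|^2\le C_E\sup_E|\psi_n|\to0.$$
Hence $(A_n-A)u\to0$ in $L^2$, and the forms converge on the core. The same bound shows that $A\in L^2(E)$, so the form is densely defined. ∎

*Proof of Theorem 1.1.* For regular $H$ we have $F(\sqrt H)=WF(|D|)W^*$. So the upper bound follows from Theorem 1.3.

In general, take $H_n$ from Lemma 6.1, and let $f,g$ be bounded and compactly supported. By Proposition 3.1 and Stone's formula, the spectral measures $\langle dE_{\sqrt{H_n}}f,g\rangle$ have densities that are uniformly bounded on bounded intervals. They are tight and converge weakly, by strong resolvent convergence. Hence
$$\langle F(\sqrt{H_n})f,g\rangle\to\langle F(\sqrt H)f,g\rangle$$
for every bounded Borel $F$. This proves the upper bound. Lemma 2.1 and the bound for the densities also pass to the limit.

For the lower bound, translate $H$ by vectors tending to infinity. Then $m_j\to0$ for each $j$, and $B_*\to0$ locally uniformly. By Lemma 2.1, the translated operators converge to $-\Delta$ in the strong resolvent sense, in suitable gauges. The argument just given shows that $F(|D|)$ is a weak limit of operators with the same norm as $F(\sqrt H)$. ∎

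*Proof of Theorem 1.2.* Parts 1 and 4 follow from Theorem 1.1 and the Euclidean results [Mi, P, CS].

For regular $H$, part 3 follows from [GWZ] by conjugation with $W$. It passes to the limit by Lemma 6.1 and Fatou's lemma.

For part 2, we may assume that $H$ is regular and $t=1$. Decompose $\sin(\sqrt H)/\sqrt H-e^{-H}$ into dyadic spectral pieces. By (4.8), (4.1) and scaling, the piece at frequency $2^j$ has norm $O(\min(2^{2j},2^{-j/2}))$ on $L^\infty$. Sum in $j$ and use (F1) for $e^{-H}$. Duality and interpolation finish the proof. ∎

## Appendix A. A uniqueness theorem

**Proposition A.1.** *Let $H_n$ be regular with mass at most $M$, and let $\lambda>0$. Let $u_n$ be smooth, with $\|u_n\|_{\ell^\infty}\le1$. Suppose that $(H_n-\lambda^2)u_n\to0$ and $|u_n|\to U$ in $L^2_{\rm loc}$. If $\int_{|x|\le T}U^2=o(T)$, then $U=0$.*

The proof uses two Carleman estimates.

**Lemma A.2.** *Let $u\in C_c^\infty$ and $g=(H-\lambda^2)u$.*

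*(a) There is $\epsilon_0>0$ such that, if the mass is at most $\epsilon_0$ and $0\le\lambda\le\frac12$, then $\|e^{x_1}u\|_{\ell^\infty}\lesssim\|e^{x_1}g\|_{\ell^1}$.*

*(b) Let $0<\lambda\le\frac18$. Suppose that $\nu$ is large and the mass in $\{|x|\ge\nu/4\}$ is at most $\epsilon$, where both thresholds depend on $\lambda$ and $M$. Let $g=g_0+g_1$, with $g_1$ supported in $T\le|x|\le2T$ and $T\ge4\nu$. Then*
$$\|1_{|x|\ge4\nu}u\|_{\ell^\infty}\le C_\lambda\nu^2e^{-c\nu}\|u\|_{\ell^\infty}+C_{\lambda,\nu}\big(\|g_0\|_{\ell^1}+T^{1/2}\|g_1\|_2\big),$$
*where $c>0$ is absolute.*

*Proof.* Take $r_0=1$, $\zeta=100+\lambda^2$ and $w=S_*u$. Then $w$ decays exponentially, and
$$(H_*-\lambda^2)w=\zeta Ku+Sg,\qquad u=\zeta w+\zeta Ku+Sg. \tag{A.1}$$
By Lemma 2.1, $K$ has small norm from weighted $\ell^\infty$ to weighted $\ell^1$ wherever the mass is small. This holds for any weight with logarithmic gradient at most one. It therefore suffices to estimate $w$ in terms of $f=(H_*-\lambda^2)w$.

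(a) Use a gauge $A_*=(a,0)$ with $\int\|a(x_1,\cdot)\|_{W^{1,\infty}}dx_1\lesssim\epsilon_0$. Put $v=(\partial_1-ia)w$. Then
$$\partial_1w=v+iaw,\qquad\partial_1v=(D_2^2-\lambda^2)w+iav-f.$$
Take the Fourier transform in $x_2$ and regard the terms with $a$ as sources.

If $\xi_2^2-\lambda^2\le\frac14$, integrate from $x_1=+\infty$. Otherwise, diagonalize and integrate each component in the direction in which its weighted propagator does not grow. This gives
$$\sup_{x_1}e^{x_1}\|(w,v)\|_{H^1\times L^2}\lesssim\int e^{x_1}\big(\|f\|_{L^2}+\|a\|_{W^{1,\infty}}\|(w,v)\|_{H^1\times L^2}\big)dx_1 .$$
Absorb the last term and use (A.1).

(b) Constants may depend on $\lambda$. Cut $w$ off to $r=|x|\ge\nu$, with a cutoff equal to one for $r\ge\nu+1$. Put $s=\log r$ and $\rho=\lambda r$.

Use a gauge $A_*=a\,ds+\alpha(s)\,d\theta$ in which $a$ has zero angular mean. Then $\alpha'-\partial_\theta a=r^2B_*$, and $|\alpha(s)-\alpha_0|\lesssim\epsilon$ for some constant $\alpha_0$. With $v=(\partial_s-ia)w$,
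$$\partial_sw=v+iaw,\qquad\partial_sv=\big((D_\theta-\alpha)^2-\rho^2\big)w+iav-r^2f. \tag{A.2}$$

For the $n$-th angular mode, put
$$\sigma=|n-\alpha_0|,\qquad\omega_n=\big(|\sigma^2-\rho^2|+\rho^{4/3}\big)^{1/2},\qquad|(y_1,y_2)|_n=\omega_n^{1/2}|y_1|+\omega_n^{-1/2}|y_2|.$$
Put also $\Phi_\sigma(\rho)=\int_\rho^\infty(\sigma^2-t^2)_+^{1/2}\,dt/t$. The uniform asymptotics of the Bessel functions [Ol] give, for $\sigma\ge0$ and $\rho\ge1$,
$$|(J_\sigma,\rho J_\sigma')|_n\lesssim e^{-\Phi_\sigma},\qquad|(Y_\sigma,\rho Y_\sigma')|_n\lesssim e^{\Phi_\sigma}.$$

Our weight is $e^\varphi$, where $\varphi=-\Phi_\nu(\lambda\max(r,\nu))$. It is bounded, $0\le\partial_r\varphi\le1$, and $\varphi(4\nu)-\varphi(\nu+2)\ge c\nu$ as a function of $r$.

*The scalar estimate.* Apply variation of parameters to the $n$-th mode of (A.2). Integrate the coefficient of $Y_\sigma$ from the left if $\sigma>\nu$, and from the right otherwise. Always integrate the coefficient of $J_\sigma$ from the right. The weighted Green function is then at most
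$$C\exp\big(-|(\Phi_\sigma-\Phi_\nu)(\rho)-(\Phi_\sigma-\Phi_\nu)(\rho')|\big).$$

The term $(n-\alpha)^2-\sigma^2$ acts with norm $O(\epsilon(1+\sigma)/\omega_n)$. The function $(1+\sigma)/\omega_n$ has a bounded integral in $s$ over $\{\rho\ge\lambda\nu\}$ when $\sigma\le2\nu$, and over $\{\rho\ge\sigma/2\}$ in general. In the remaining region it is bounded, and the Green function decays exponentially in $|s-s'|$. So this term can be absorbed, and
$$\sup_se^\varphi|(w_n,v_n)|_n\lesssim\int e^\varphi\big|\big(iaw,\ iav-r^2f\big)_n\big|_n\,ds. \tag{A.3}$$
We take $\ell^2$ norms in $n$ and use Minkowski's inequality.

*The magnetic term.* Put $b(s)=r^2\int\sum_{k\le2}|\nabla^kB_*|\,d\theta$, so that $\int b\,ds\lesssim\epsilon$. We claim that multiplication by $a$ has norm $O(b(s))$ on $\ell^2(\omega_n^{\pm1})$.

On Fourier coefficients, it is a superposition of modulated discrete Hilbert transforms of total weight $O(b(s))$. Also
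$$|k\,\hat a(k)|\lesssim b(s)(1+|k|/r)^{-2}.$$
Write $\omega_n\approx\tilde\omega_n(1+\sigma/\rho)$, where $\tilde\omega_n=\min(\omega_n,\rho)$. The weight $\tilde\omega_n$ is comparable to the minimum of $\rho$ and the two weights $\rho^{1/2}(|n-\alpha_0\pm\rho|+\rho^{1/3})^{1/2}$. It is thus uniformly in $A_2(\mathbb Z)$, and the Hilbert transform is bounded on $\ell^2(\tilde\omega_n^{\pm1})$ [HMW].

Conjugation by $(1+\sigma/\rho)^{\pm1/2}$ changes the kernel by at most $|k\,\hat a(k)|/\rho$. This error is dominated by $Cb(s)$ times the maximal function. The claim follows, and the terms with $a$ in (A.3) can be absorbed.

*The sources.* We have $\sum_{\sigma\le2\rho}\omega_n^{-1}\lesssim1$, and $\omega_n\gtrsim\rho$ for the other modes. Hence, for every arc $I$ of length $O(1/r)$,
$$\|h\|_{L^2(I)}\lesssim r^{-1/2}\|\hat h\|_{\ell^2(\omega_n)}.$$
So the left side of (A.3) controls $\|e^\varphi w\|_{\ell^\infty}$. By duality, a source $f$ contributes at most $C\|e^\varphi f\|_{\ell^1}$.

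Also $\int_{r\approx T}\omega_n^{-1}ds\lesssim1/T$. By the Cauchy–Schwarz inequality, a source supported in $r\approx T$ therefore contributes at most $CT^{1/2}\|f\|_2$. The exponential tails of $Sg_1$ can be summed dyadically.

Finally, the cutoff and the region $r\le\nu+2$ contribute $O(\nu^2e^{\varphi(\nu+2)}\|u\|_{\ell^\infty})$. Now use (A.1) and divide by $e^{\varphi(4\nu)}$. ∎

*Proof of Proposition A.1.* We may assume that the masses converge vaguely to a finite measure $\mu_\infty$. We apply Lemma A.2 to cutoffs of $u_n$, after dilation.

Each time, we first multiply $B_n$ and $V_n$ by a cutoff equal to one on a slightly larger convex region. In that region this changes the equation only by a gauge transformation. As $n\to\infty$, Caccioppoli's inequality bounds the commutator terms by $L^2$ norms of $U$ near the support of the gradient of the cutoff.

**Step 1: rapid decay.** Dilate by a large factor $\tau$, so that the frequency becomes $\lambda/\tau\le\frac18$. Apply (b) with a cutoff at radius $T$. Let $n\to\infty$ and then $T\to\infty$. The term with $g_1$ disappears by hypothesis, so
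$$\|1_{|x|\ge4\nu}U\|_{\ell^\infty}\le C_\tau\nu^2e^{-c\nu}$$
in the dilated variables, for all large $\nu$. Since $\tau$ is arbitrary, $U$ decays in $L^2$ faster than every exponential.

**Step 2: vanishing in a half-plane.** Choose $c_1$ with $\mu_\infty(\{x_1\ge c_1-2\})<\epsilon_0$. Apply (a) at scale $1/\tau$, with a cutoff that passes from $0$ to $1$ in $c_1-1\le x_1\le c_1$ and a cutoff at a large radius. Step 1 removes the latter. For all $x$ with $x_1>c_1+1$, we obtain
$$e^{\tau x_1}\|U\|_{L^2(D(x,1/\tau))}\lesssim\tau^Ce^{\tau c_1}.$$
Letting $\tau\to\infty$ shows that $U$ vanishes in a half-plane.

**Step 3: continuation.** Suppose that $U\ne0$. Then the boundary of $\operatorname{supp}U$ is infinite. Only finitely many points have $\mu_\infty$-mass at least $\epsilon_0/2$. We can therefore choose $x^*\notin\operatorname{supp}U$ with a nearest point $x^0\in\operatorname{supp}U$ such that $\mu_\infty(\{x^0\})<\epsilon_0/2$.

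Apply the conformal map $x\mapsto1/(x-x^*)$, in complex notation, followed by a rotation. The mass is preserved, and $\lambda^2$ becomes a locally bounded potential. The support now lies in a disc whose rightmost point is the image of $x^0$. Let $c_2$ be its first coordinate.

Apply (a), with $\lambda=0$ and at scale $1/\tau$, using a cutoff to a small disc about this point. The bounded potential contributes a multiple of the area of that disc, so it can be absorbed. In the limit $n\to\infty$, the commutator terms lie in $\{x_1\le c_2-\delta\}$ for some $\delta>0$. Letting $\tau\to\infty$, we find that $U$ vanishes near $x^0$. This is a contradiction. ∎
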